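\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Ss}{\mathbb{S}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Ee}{\mathbb{E}}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\Gg}{\mathbb{G}}
\newcommand{\Ww}{\mathbb{W}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\Bb}{\mathcal{B}}
\newcommand{\Ii}{\mathcal{I}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Nrd}{\mathrm{Nrd}}
\newcommand{\Cont}{\mathrm{Cont}}
\newcommand{\Map}{\mathrm{Map}}
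\newcommand{\can}{\mathrm{can}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\DeclareMathOperator*{\colim}{colim}

\title[The $K(n+1)$-local $K$-theory of $E_n$]{The $K(n+1)$-local algebraic $K$-theory of height $n$ Morava $E$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E_n$ be Morava $E$-theory of height $n\geq1$ at a prime $p$. By chromatic redshift, $L_{K(n+1)}K(E_n)$ is nonzero. We identify this $\Ee_\infty$-ring for all $n$ and $p$. It is the homotopy fixed point spectrum of $E_{n+1}$ under an explicit profinite group, built from the absolute Galois group of $\Ff_{p^{n+1}}((s))$ and the Morava stabilizer groups of heights $n$ and $n+1$. Moreover, $E_{n+1}$ is a Galois extension of it. This is an analogue at every height of the theorems of Suslin and Thomason on the $K$-theory of fields. It proves a Galois-theoretic form of the prediction of Ausoni and Rognes that $E_{n+1}$ arises from height $n$ by algebraic $K$-theory and separable closure. The proof uses a cyclotomic ring spectrum which tilts between the two heights. As an application, we show that no $\Ee_\infty$-ring has $K(n+1)$-local $K$-theory equivalent to $E_{n+1}$ itself.
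\end{abstract}

\maketitle

\section{Introduction}
Let $p$ be a prime and $n\geq1$. Let $\Gamma_n$ be the Honda formal group law over $\Ff_p$, whose $p$-series is $z^{p^n}$. We write $E_n$ for the Morava $E$-theory of $\Gamma_n$ over $\Ff_{p^n}$, and $\Gg_n=\Ss_n\rtimes\Gal(\Ff_{p^n}/\Ff_p)$ for its automorphism group.

Yuan \cite{Yua21} proved that $L_{K(n+1)}K(E_n)\neq0$, and Burklund--Schlank--Yuan \cite{BSY22} deduced chromatic redshift for $\Ee_\infty$-rings by mapping them to Morava $E$-theories. Zha \cite{Zha26a,Zha26b} recently showed that, for connective rings of positive height, the increase in height under iterated $K$-theory is already visible in iterated topological Hochschild homology. The essential case is again Morava $E$-theory. These theorems say that certain localized spectra are nonzero, and they leave open what those spectra are. In this paper we answer that question for $L_{K(n+1)}K(E_n)$.

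At height zero the answer is classical. By Suslin \cite{Sus83}, the $K(1)$-local $K$-theory of an algebraically closed field of characteristic different from $p$ is $E_1$. By Thomason \cite{Tho85}, that of a suitable field is the homotopy fixed point spectrum of $E_1$ under the absolute Galois group. Ausoni--Rognes \cite{AR08} conjectured that $L_{K(n+1)}K(\Omega_n)\simeq E_{n+1}$, where $\Omega_n$ is a separable closure of a hypothetical fraction field of the $K(n)$-local sphere; see also \cite{Rog14}. The evidence comes from computations with finite coefficients, whose answers resemble Galois cohomology. These were made for topological $K$-theory at $p\geq5$ in \cite{AR02,Aus10}, and for the syntomic cohomology of $\mathrm{BP}\langle n\rangle$ in \cite{AK26}, following the finiteness theorem of Hahn--Wilson \cite{HW22}. Cyclotomic redshift \cite{BCSY25} relates certain abelian Galois extensions at heights $n$ and $n+1$. As far as we know, the ring $L_{K(n+1)}K(E_n)$ has not been identified for any $n\geq1$.

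We now describe the Galois group in question. Put $q=p^{n+1}$ and $k=\Ff_q$. The group $\Gg_{n+1}$ acts faithfully on the ring $k[[s]]$ of functions on $\Gamma_{n+1}$. Let $F$ be the completed perfection of $k((s))$, let $C$ be the completion of an algebraic closure $\overline F$, and set
\[\Pi:=\{\text{continuous automorphisms of $C$ which act on $k((s))$ by an element of $\Gg_{n+1}$}\}.\]
This is a profinite group for the topology of pointwise convergence, and there is an extension
\[1\longrightarrow\Gal(F)\longrightarrow\Pi\longrightarrow\Gg_{n+1}\longrightarrow1 .\]
In particular, $\Pi$ acts on $E_{n+1}$. Over $\Oo_F$ there is a canonical $\Gg_{n+1}$-equivariant deformation of $\Gamma_{n+1}$ whose generic fiber has height $n$. Its monodromy is a continuous surjection
\[\rho\colon\Pi\longrightarrow\Gg_n;\]
see Section \ref{sec4}. For a closed subgroup $H\subseteq\Gg_n$, let $\Pi_H=\rho^{-1}(H)$. Let $\overline\Pi_H$ be the quotient of $\Pi_H$ obtained by replacing the normal subgroup $\Gal(F)\cap\Pi_H$ by its maximal pro-$p$ quotient. The first theorem is the main result, and the case $H=1$ describes the $K$-theory of $E_n$.

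\begin{thm}\label{thm1}
For every prime $p$, every $n\geq1$ and every closed subgroup $H\subseteq\Gg_n$, there is an equivalence of $\Ee_\infty$-rings
\[L_{K(n+1)}K(E_n^{hH})\simeq E_{n+1}^{h\Pi_H}.\]
The resulting map to $E_{n+1}$ is a descendable $K(n+1)$-local pro-Galois extension with group $\overline\Pi_H$. In particular, there is a spectral sequence
\[H^i_{\mathrm{cts}}(\Pi_H,\pi_jE_{n+1})\Longrightarrow\pi_{j-i}L_{K(n+1)}K(E_n^{hH})\]
with a horizontal vanishing line on a finite page.
\end{thm}

Morava $E$-theory over $\overline\Ff_p$ has no nontrivial connected finite Galois extensions \cite{BR08,Mat16}. Thus $E_{n+1}(\overline\Ff_p)$ is the separable closure of $L_{K(n+1)}K(E_n)$, and the prediction of Ausoni--Rognes holds if the separable closure is taken after $K$-theory. For $n=1$, the theorem determines the $K(2)$-localizations of $K(\mathrm{ku})$ and $K(\mathrm{ko})$, and of the iterated $K$-theories $K(K(\mathbb C))$ and $K(K(\Ff_\ell))$ for $\ell\neq p$. Iterating it gives $\Ee_\infty$-maps $K^{(r)}(E_n)\to E_{n+r}$. The definition of $\Pi$ also makes sense for $n=0$. There it gives $\Gal(\mathbb Q_p)$, by the theory of the field of norms \cite{Win83}, and the formula becomes Thomason's description of $L_{K(1)}K(\mathbb Q_p)$.

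We deduce Theorem \ref{thm1} from a computation of $E_{n+1}$-homology. Let $D_H$ be the perfect ring of locally constant $\Gal(F)$-equivariant functions $\Gg_n/H\to\overline F$. Let $E_{n+1}(D_H)$ be its Lubin--Tate theory, and let $\Fr$ be the automorphism induced by $a\mapsto a^q$.

\begin{thm}\label{thm2}
There is a $\Gg_{n+1}$-equivariant equivalence of $\Ee_\infty$-$E_{n+1}$-algebras
\[L_{K(n+1)}\bigl(E_{n+1}\otimes K(E_n^{hH})\bigr)\simeq E_{n+1}(D_H)^{h\Fr}.\]
In particular, the even and odd groups of the $2$-periodic Morava $K$-homology of $K(E_n^{hH})$ are the kernel and the cokernel of $a\mapsto a^q-a$ on $D_H$.
\end{thm}

For the proof, we attach a cyclotomic $\Ee_\infty$-ring $B_D$ to every finite \'etale $F$-algebra $D$. The $K(n)$-localization of $B_D$ is a Lubin--Tate theory of height $n$ over $D$, while the $K(n+1)$-localization of its circle fixed points is one of height $n+1$ over $D$. A calculation with formal groups produces a cyclotomic map to $B_D$ from the topological Hochschild homology of a connective model of $E_n^{hH}$, for $H$ open and $D=D_H$. We then compare the two sides using purity in $K$-theory and almost purity.

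Several ideas come from earlier work. The ring $B_D$ is built from the shift construction of Nikolaus--Scholze \cite{NS18}, which describes $\THH(\Ff_p)$ and, by Devalapurkar--Raksit \cite{DR25}, also $\THH(\Zz)$. The use of $E_{n+1}^{tC_p}$ to study redshift is due to Yuan \cite{Yua21}. The Galois extension defined by the monodromy was studied by Gross \cite{Gro79} and Torii \cite{Tor03}, and it also appears in recent work on chromatic splitting \cite{BMR26}.

The last theorem shows that the order of separable closure and $K$-theory matters: the conjectural $\Omega_n$ cannot be a commutative ring spectrum.

\begin{thm}\label{thm3}
Let $n\geq1$ and let $R$ be an $\Ee_\infty$-ring. If $L_{K(n+1)}K(R)$ is nonzero, then it is not complex orientable. In particular, it is not a Morava $E$-theory.
\end{thm}

\subsection*{Organization}
Section \ref{sec2} collects the results that we use. In Section \ref{sec3} we construct $B_D$ and compute its localized topological cyclic homology. In Section \ref{sec4} we study $L_{K(n)}B_D$ and define $\rho$. Theorems \ref{thm2}, \ref{thm1} and \ref{thm3} are proved in Sections \ref{sec5}, \ref{sec6} and \ref{sec7}, respectively.

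\subsection*{Conventions}
Categories are $\infty$-categories, and maps between $\Ee_\infty$-rings are $\Ee_\infty$-maps. In addition:
\begin{enumerate}
\item We put $h=n+1$, $E=E_h$ and $e=\tau_{\geq0}E$. Thus $\pi_*e=W(k)[[u_1,\dots,u_n]][u]$ with $|u|=2$. We put $\mm=(p,u_1,\dots,u_n)$ and $I_n=(p,u_1,\dots,u_{n-1})$. Quotients of module spectra by these ideals are iterated cofibers.
\item $T$ is the circle group. We fix a complex orientation $t$ of $e$ such that the formal group law $G$ with coordinate $z=ut$ is defined over $\Zz_p[[u_1,\dots,u_n]]$, lifts $\Gamma_h$, and satisfies $[p](z)\equiv u_nz^{p^n}+_Gz^q$ modulo $I_n$. We put $\langle p\rangle(z)=[p](z)/z$.
\item We write $\Kk(R)=L_{K(h)}K(R)$ and $\Tt(X)=L_{K(h)}\TC(X)$. The $K(h)$-local tensor product is $\hot$.
\item $\Cont(S,k)$ is the ring of locally constant functions on a profinite set $S$. The image of $\pi\in\Pi$ in $\Gg_h$ is $\bar\pi$. We call an automorphism of $C$ \emph{inertial} if it is trivial on the residue field.
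\item Equivariance for $\Gg_h$ or $\Pi$ refers to the underlying discrete group.
\end{enumerate}

\section{Recollections on Lubin--Tate theories and cyclotomic spectra}\label{sec2}
Call a $K(m)$-local $\Ee_\infty$-ring $X$ a \emph{Lubin--Tate ring} if it is even and $2$-periodic, the sequence $p,v_1,\dots,v_{m-1}$ is regular on $\pi_*X$, and the degree zero part of the quotient is perfect. We call this perfect ring the residue ring. For a $K(m)$-local algebra over a Lubin--Tate ring, evenness and regularity hold as soon as the iterated cofiber of this sequence is even.

By \cite[Theorem 5.0.2]{Lur18}, the functor sending a Lubin--Tate ring to its residue ring together with its formal group is fully faithful. Moreover, every formal group law of exact height $m$ over a perfect ring occurs. In particular, mapping spaces between Lubin--Tate rings are discrete. A map is determined by its effect on residue rings and by the image of a coordinate, viewed as a power series over the residue ring of the target.

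For a perfect $k$-algebra $D$, we write $E(D)$ for the Lubin--Tate ring of $\Gamma_h$ over $D$. For a profinite group $N$ mapping continuously to $\Gg_h$, the rings $E(\Cont(N^\bullet,k))$ form a cosimplicial diagram. Its totalization is, by definition, $E^{hN}$. Its homotopy groups form the complex of continuous cochains of $N$ with values in $\pi_*E$.

For an open subgroup $V\subseteq\Gg_n$, put $A_V=E_n^{hV}$. By Devinatz--Hopkins \cite{DH04}, the maps $A_V\to E_n$ indexed by $\Gg_n/V$ induce an equivalence
\begin{equation}\label{eq:DH}
L_{K(n)}(E_n\otimes A_V)\simeq\prod_{\Gg_n/V}E_n .
\end{equation}
The same holds with $E_n$ replaced by $A_U$, where $U\subseteq V$ is open and normal in $\Gg_n$. For closed $H$, we have $E_n^{hH}\simeq L_{K(n)}\colim_{V\supseteq H}A_V$.

Let $\Ww(A)$ denote the spherical Witt vectors of a perfect ring $A$. For a $p$-complete $\Ee_\infty$-ring $X$, the space of maps $\Ww(A)\to X$ is the set of ring maps $A\to\pi_0(X)/p$; see \cite[Proposition 2.2]{BSY22}.

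A cyclotomic spectrum is a spectrum $X$ with $T$-action and an equivariant map $\varphi\colon X\to X^{tC_p}$. For bounded below $X$ we have, after $p$-completion,
\[\TC(X)=\mathrm{fib}(\varphi^{hT}-\can\colon X^{hT}\to X^{tT}),\qquad \mathrm{fib}(\can)\simeq\Sigma X_{hT};\]
see \cite{NS18}. If $X$ is $K(h)$-acyclic, then $\can$ is a $K(h)$-equivalence. In that case $\varphi$ induces an endomorphism of $L_{K(h)}(X^{hT})$, and
\begin{equation}\label{eq:T}
\Tt(X)\simeq\bigl(L_{K(h)}(X^{hT})\bigr)^{h\varphi}.
\end{equation}
We use the following two theorems.
\begin{enumerate}
\item[(a)] The functor $\TC/p$ preserves colimits of connective cyclotomic spectra \cite[\S2]{CMM21}. Hence so does $\Tt$, as a functor to $K(h)$-local spectra.
\item[(b)] The functor $\Kk$ inverts $T(n)\oplus T(h)$-equivalences of ring spectra. For connective $R$, the trace $\Kk(R)\to\Tt(\THH(R))$ is an equivalence, because $h\geq2$. Both statements are in \cite{LMMT24}.
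\end{enumerate}
Recall also that a $K(m)$-equivalence between $e$-modules, or between $L_h$-local spectra, is a $T(m)$-equivalence for $m\geq1$.

We need (b) with coefficients. The argument is the one behind the corepresentability of $\mathrm{TR}$; compare \cite{McC21}.

\begin{lem}\label{lem:purity}
Let $R\to R'$ be a $T(n)\oplus T(h)$-equivalence of connective ring spectra. For every connective cyclotomic spectrum $Z$, the map $Z\otimes\THH(R)\to Z\otimes\THH(R')$ is inverted by $\Tt$.
\end{lem}
\begin{proof}
The class of $Z$ for which this holds is closed under retracts, extensions and, by (a), colimits. By (b), it contains $\THH(\Ss[\mathbb N])$. So it contains the summand $J=\bigoplus_{a\geq0}\Sigma^\infty_+T/C_{p^a}$ formed by the weights which are powers of $p$.

Let $Q$ be a $j$-connective cyclotomic spectrum. To give a cyclotomic map $\Sigma^jJ\to Q$, it suffices to give classes $x_a\in\pi_jQ^{hC_{p^a}}$ such that $\varphi(x_a)=\can(x_{a+1})$ in the homotopy of $(Q^{tC_p})^{hC_{p^a}}\simeq Q^{tC_{p^{a+1}}}$. Given $x_a$, the obstruction to finding $x_{a+1}$ lies in $\pi_{j-1}Q_{hC_{p^{a+1}}}=0$. Thus there is a map $\bigoplus\Sigma^jJ\to Q$ which is surjective on $\pi_j$.

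Now put $Z_0=0$. Given $Z_j\to Z$ with $j$-connective cofiber $Q$, put $Z_{j+1}=Z\times_Q\bigoplus\Sigma^jJ$. This is an extension of $\bigoplus\Sigma^jJ$ by $Z_j$, and $Z_{j+1}\to Z$ has $(j+1)$-connective cofiber. Hence $Z\simeq\colim Z_j$ lies in the class.
\end{proof}

Finally, let $X$ be an $\Ee_\infty$-ring with $T$-action. The identity extends uniquely to an equivariant map $\THH(X)\to X$, and we define
\[\psi\colon X\longrightarrow\THH(X)\xrightarrow{\ \varphi\ }\THH(X)^{tC_p}\longrightarrow X^{tC_p}.\]
This is natural in equivariant maps. For a trivial action it is the Tate-valued Frobenius \cite[\S IV.2]{NS18}. If $X$ is a cyclotomic $\Ee_\infty$-ring, let $\Rr(X)$ be the equalizer of $\varphi,\psi\colon X\to X^{tC_p}$. Since $\THH(R)$ is the free $\Ee_\infty$-ring with $T$-action on $R$, maps $R\to\Rr(X)$ are the same as maps of cyclotomic $\Ee_\infty$-rings $\THH(R)\to X$.

\section{The cyclotomic $\Ee_\infty$-ring $B_D$}\label{sec3}
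For a connective cyclotomic $\Ee_\infty$-ring $X$, put $\mathrm{sh}(X)=\tau_{\geq0}(X^{tC_p})$. The Frobenius of $X$ lifts to $\bar\varphi\colon X\to\mathrm{sh}(X)$. The composite
\begin{equation}\label{eq:sh}
\mathrm{sh}(X)\longrightarrow X^{tC_p}\xrightarrow{\ \bar\varphi^{tC_p}\ }\mathrm{sh}(X)^{tC_p}
\end{equation}
makes $\mathrm{sh}(X)$ a cyclotomic $\Ee_\infty$-ring and $\bar\varphi$ a cyclotomic map \cite[\S IV.4]{NS18}. Let $B_0$ be $e$ with the trivial cyclotomic structure, and let $B_{a+1}=\mathrm{sh}(B_a)$.

\begin{lem}\label{lem:Ba}
For $a\geq1$, the ring $B_a$ is even and
\[\pi_*B_a^{hT}\cong P_a[x,t]/(xt-\xi),\qquad P_a=\pi_0E[[s_a]],\qquad |x|=2.\]
Here $s_{i-1}=[p](s_i)$, $\xi=\langle p\rangle(s_1)$ and $u=xs_1$. The map $B_a\to B_{a+1}$ preserves $x$, $t$ and the $s_i$. The map $\varphi^{hT}\colon B_a^{hT}\to B_a^{tT}$ is $e$-linear, and it sends $s_i$ to $[p](s_i)$ and $x$ to $t^{-1}$.
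\end{lem}
\begin{proof}
Put $s_0=ut$ and $P_0=\pi_0E[[s_0]]$. For $a\geq0$ we have $\pi_*B_a^{tT}=P_a[t^{\pm1}]$, directly if $a=0$ and by induction otherwise. Since $[p](t)=t\langle p\rangle(s_0)$ is a nonzerodivisor,
\[\pi_*B_a^{tC_p}=(P_a/\langle p\rangle(s_0))[t^{\pm1}].\]
So $B_{a+1}$ is even. The map $B_{a+1}^{hT}\to(B_a^{tC_p})^{hT}\simeq B_a^{tT}$ is injective on homotopy groups and bijective in nonnegative degrees, and it sends $t$ to $[p](t)$. Its image is therefore generated by $P_a$, $t^{-1}$ and $[p](t)$. Let $s_{i+1}$ and $x$ be the preimages of $s_i$ and $t^{-1}$. This gives the presentation.

By \eqref{eq:sh}, the map $B_a\to B_{a+1}$ is obtained by applying $\mathrm{sh}$ to $B_{a-1}\to B_a$. Hence it preserves the named elements, by induction. The last claim follows, since $\varphi^{hT}$ is the composite $B_a^{hT}\to B_{a+1}^{hT}\to B_a^{tT}$.
\end{proof}

Let $B$ be the $\mm$-completion of $\colim B_a$. The $C_p$-Tate construction of a connective $\mm$-complete $e$-module is $\mm$-complete, so $B$ is a cyclotomic $\Ee_\infty$-$e$-algebra. The sequence $p,u_1,\dots,u_n$ is regular on $P_a/\xi$. Hence $B$ is even, and $P=\pi_0B^{hT}$ is the $(\mm,\xi)$-completion of $\colim P_a$.

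Modulo $\mm$ we have $s_{a-1}=s_a^q$ and $\xi=s_1^{q-1}$. Writing $s$ for the class of $s_0$, we obtain $P/\mm=\Oo_F$. This identification is $\Gg_h$-equivariant. Indeed, each map $\pi_0E^{BT}=\pi_0E[[z]]\to P$ with $z\mapsto s_a$ is equivariant by construction. Since $\Oo_F$ is perfect, $P/p\to\Oo_F$ has a unique section. This gives a map $\Ww(\Oo_F)\to B^{hT}$ and an isomorphism $P\cong W(\Oo_F)[[u_1,\dots,u_n]]$.

Now let $D$ be a finite \'etale $F$-algebra or the field $C$. Its ring of integers $\Oo_D$ is perfect, complete, and flat over $\Oo_F$. We make $\Ww(\Oo_D)$ cyclotomic by using the trivial action and the Frobenius
\[\Ww(\Oo_D)\xrightarrow{\ \Fr\ }\Ww(\Oo_D)\longrightarrow\Ww(\Oo_D)^{tC_p},\]
where the second map is the canonical one. By Lemma \ref{lem:Ba}, $\varphi$ induces $\Fr$ on $P/\mm$. So the universal property of $\Ww$ makes $\Ww(\Oo_F)\to B$ a cyclotomic map in a unique way. Define
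\[B_D:=\bigl(B\otimes_{\Ww(\Oo_F)}\Ww(\Oo_D)\bigr)^\wedge_\mm .\]
No choices were made, so $B_D$ is functorial for pairs consisting of $g\in\Gg_h$ and a $g$-semilinear map $D\to D'$, continuous in the case of $C$. In particular, $\Pi$ acts on $B_C$.

\begin{prop}\label{prop:BD}
The ring $B_D$ is even and $K(h)$-acyclic, and
\[\pi_*B_D^{hT}\cong P_D[x,t]/(xt-\xi),\qquad P_D=W(\Oo_D)[[u_1,\dots,u_n]].\]
The Frobenius $B_D\to B_D^{tC_p}$ is a connective cover. There are natural equivalences
\[L_{K(h)}(B_D^{hT})\simeq E(D),\qquad \Tt(B_D)\simeq E(D)^{h\Fr}.\]
In particular, the unit $E\to\Tt(B_C)$ is an equivalence.
\end{prop}
\begin{proof}
By flatness, $\pi_*(B_D/\mm)=(\Oo_D/\xi)[x]$. This gives the evenness and the formula. The element $u=xs_1$ is nilpotent in this ring, so $B_D$ is $K(h)$-acyclic. On $P_D$, the map $\varphi$ fixes the $u_i$ and acts on $\Oo_D$ by $\Fr$, so it is bijective. Since $\varphi(x)=t^{-1}$ and $\pi_*B_D^{tC_p}=(P_D/\varphi(\xi))[t^{\pm1}]$, the Frobenius is a connective cover.

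Inverting $u$ in $\pi_*(B_D^{hT}/\mm)$ gives $D[u^{\pm1}]$. So $L_{K(h)}(B_D^{hT})$ is a Lubin--Tate ring over $E$ with residue ring $D$, and $\varphi$ acts on it by $\Fr$. Now apply \eqref{eq:T}. The last claim holds because $a\mapsto a^q-a$ is surjective on $C$ with kernel $k$.
\end{proof}

The next lemma uses a device from \cite{AMMN22} and \cite{DR25}.

\begin{lem}\label{lem:shift}
Let $X$ be a connective $K(h)$-acyclic cyclotomic spectrum. Then the natural map $E\hot\Tt(X)\to\Tt(B\otimes X)$ is an equivalence.
\end{lem}
\begin{proof}
By (a), $E\hot\Tt(X)\simeq\Tt(B_0\otimes X)$. Let $Q$ be the cofiber of $B_a\to B_{a+1}$. By \eqref{eq:sh}, the square formed by the two Frobenius maps has the diagonal filler $B_{a+1}\to B_a^{tC_p}$. Hence $Q$ has null Frobenius, and so does $Q\otimes X$. It follows that $\TC(Q\otimes X)$ is $p$-adically $\Sigma(Q\otimes X)_{hT}$, which is $K(h)$-acyclic. By (a), we may therefore replace $B_0$ by $\colim B_a$. Finally, $\colim B_a\to B$ is an equivalence modulo $\mm$, and reduction modulo $\mm$ detects equivalences of $K(h)$-local $E$-modules.
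\end{proof}

We will also need the following form of almost purity.

\begin{lem}\label{lem:almost}
Let $D$ be finite \'etale over $F$, and let $Y$ be a connective cyclotomic $B$-module. Then
\[E(D)\otimes_{E(F)}L_{K(h)}(Y^{hT})\longrightarrow L_{K(h)}\bigl((B_D\otimes_BY)^{hT}\bigr)\]
is an equivalence. If $D$ is a Galois algebra over $F$ with group $N$, then $\Tt(Y)\simeq\Tt(B_D\otimes_BY)^{hN}$.
\end{lem}
\begin{proof}
Choose an $F$-basis $d_1,\dots,d_r$ of $D$ inside $\Oo_D$. The trace form is nondegenerate, so $\Oo_D/\Oo_F^r$ is killed by a power of $s$. The Teichm\"uller lifts of the $d_i$ give an equivariant $B$-module map $B^r\to B_D$. Let $Q$ be its cofiber, and put $M=Q^{hT}/\mm$. Then
\[\pi_*M\cong(\Oo_D/\Oo_F^r)\otimes_{\Oo_F}\pi_*(B^{hT}/\mm).\]
Ideals of $\Oo_F$ are flat and countably generated, so $\Oo_F$ has global dimension at most two. The ring $\pi_*(B^{hT}/\mm)$ is free over $\Oo_F$, and it is the quotient of $\pi_*B^{hT}$ by a regular sequence. Hence $\pi_*M$ has finite projective dimension over $\pi_*B^{hT}$.

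A power of $s_0$ acts by zero on $\pi_*M$. By the universal coefficient spectral sequence, a larger power is null as a $B^{hT}$-module endomorphism of $M$. We have $Q/\mm\simeq B\otimes_{B^{hT}}M$ equivariantly, because $B$ is the cofiber of $t$ on $B^{hT}$. So a power of $s_0$ is null on $(Q\otimes_BY)^{hT}/\mm$. But $s_0$ is a unit in $E(F)$. Therefore $(Q\otimes_BY)^{hT}$ is $K(h)$-acyclic. This proves the first claim, since the lifts of the $d_i$ form a basis of $E(D)$ over $E(F)$.

In the Galois case, a normal basis shows that $E(D)$ is an induced $N$-object in $E(F)$-modules, with homotopy fixed points $E(F)$. The second claim now follows from the first and \eqref{eq:T}.
\end{proof}

\section{The $K(n)$-localization of $B_D$ and the homomorphism $\rho$}\label{sec4}
We first single out a deformation of $\Gamma_h$ over $\Oo_F$. Modulo $I_n$, write $[p](z)=z^{p^n}g(z)$, so that $g(0)=u_n$. Consider the element $g(s_1)$ of $P/I_n=\Oo_F[[u_n]]$. Its constant term is $s^{(q-p^n)/q}$. The map $P\to\pi_0E$ which kills all $s_a$ induces the reduction map $\Oo_F[[u_n]]\to k[[u_n]]$, and it sends $g(s_1)$ to $u_n$. By Weierstrass preparation, there is a unique nonzero $\varpi$ in the maximal ideal of $\Oo_F$ such that
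\begin{equation}\label{eq:xi}
\xi\equiv(\text{unit})\cdot s_1^{p^n-1}(u_n-\varpi)\pmod{I_n}.
\end{equation}

For $b$ in the maximal ideal of $\Oo_C$, let $G_b$ be the specialization of $G$ at $I_n=0$ and $u_n=b$. Let $\sigma_a\in\Oo_F$ be the value of $s_a$ at $u_n=\varpi$. Then $g(\sigma_1)=0$, and $\sigma_1\neq0$ because $\varpi\neq0$. So $\sigma_a$ is a point of exact order $p^a$ on $G_\varpi$. Since $s_a\equiv s^{1/q^a}$ modulo $u_n$, we have
\begin{equation}\label{eq:norms}
s=\lim_{a\to\infty}\sigma_a^{q^a}.
\end{equation}
The $\sigma_a$ are algebraic over $k((\varpi))$. Hence $C$ is also the completed algebraic closure of $k((\varpi))$.

\begin{lem}\label{lem:MD}
The ring $M_D:=L_{K(n)}B_D$ is the Lubin--Tate ring of the height $n$ formal group law $G_\varpi$ over $D$. The ring $M_D':=L_{K(n)}(B_D^{tC_p})$ is the Lubin--Tate ring of $G_{\varpi^q}$ over $D$. The map $\varphi\colon M_D\to M'_D$ is an equivalence, which induces $\Fr$ on $D$ and preserves the coordinate $z$.
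\end{lem}
\begin{proof}
The $K(n)$-localization of an $e$-module is obtained by inverting $u$ and $u_n$ and completing at $I_n$. The generators of $I_n$ form a regular sequence on $\pi_*B_D=(P_D/\xi)[x]$. By \eqref{eq:xi}, inverting $u=xs_1$ and $u_n$ in the quotient gives $D[u^{\pm1}]$, with $u_n=\varpi$. This proves the first claim. The others follow from Proposition \ref{prop:BD}, since $\varphi$ is $e$-linear and $\varphi(u_n-\varpi)=u_n-\varpi^q$.
\end{proof}

Put $\Ii=\Map(E_n,M_C)$. This is the set of pairs $(\iota,y)$, where $\iota\colon\Ff_{p^n}\to C$ is an embedding and $y\in C[[z]]$ is an isomorphism $G_\varpi\to\Gamma_n$. It is a $\Gg_n$-torsor, and $\Pi$ acts on it through $M_C$. Fix $f_0\in\Ii$, and define $\rho\colon\Pi\to\Gg_n$ by
\[\pi\circ f_0=f_0\circ\rho(\pi).\]
To obtain the series belonging to $\pi\circ f_0$, one applies $\pi$ to the coefficients of $y$ and substitutes $\bar\pi(z)$ for $z$. The resulting coefficients depend continuously on $\pi$, so $\rho$ is continuous.

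We use the theorem of Gross \cite[Theorem 3.5]{Gro79} that the inertia group of $k((\varpi))$ acts transitively on the isomorphisms $G_\varpi\to\Gamma_n$. Write $\Nrd\colon\Ss_m\to\Zz_p^\times$ for the reduced norm, which is surjective.

\begin{prop}\label{prop:rho}
The homomorphism $\rho$ is surjective. Every element of $\Ss_h$ of reduced norm one has an inertial lift in the kernel of $\rho$.
\end{prop}
\begin{proof}
Regard $G_\varpi$ as a $p$-divisible group of dimension one and height $h$ over $\Oo_C$. Over $C$, its connected part is identified with $\Gamma_n$ by $f_0$, and its \'etale part is identified with $\mathbb Q_p/\Zz_p$ by the $\sigma_a$. Consider an automorphism of $G_\varpi$ covering an inertial automorphism of $\Oo_C$. It induces $\alpha\in\Ss_h$ on the special fiber, $\gamma\in\Ss_n$ on the connected part, and $c\in\Zz_p^\times$ on the \'etale part. We claim that
\begin{equation}\label{eq:det}
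\Nrd(\alpha)=\Nrd(\gamma)\,c.
\end{equation}
Indeed, the Dieudonn\'e module of $G_\varpi$ is free of rank $h$ over $W(\Oo_C)$. On its top exterior power, the Frobenius is $p$ times a bijection. The fixed points of this bijection form a free $\Zz_p$-module of rank one, which is unchanged by base change to the residue field or to $C$. Computing the action on this module in these two ways gives \eqref{eq:det}.

The action of $\Pi$ on $G_\varpi$ preserves the sections $\sigma_a$, since the maps $z\mapsto s_a$ are equivariant. So $\Nrd(\rho(\pi))=\Nrd(\bar\pi)$ for inertial $\pi\in\Pi$.

Now let $\gamma\in\Ss_n$ have reduced norm one. By Gross's theorem, $\gamma$ is induced by an inertial automorphism $\tau$ of $C$ over $k((\varpi))$, acting on $G_\varpi$ by base change. Here $\alpha=1$, so $c=1$. Thus $\tau$ fixes all $\sigma_a$, and it fixes $s$ by \eqref{eq:norms}. That is, $\tau\in\Gal(F)$ and $\rho(\tau)=\gamma$.

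Every element of $\Ss_h$ has an inertial lift in $\Pi$. The last two paragraphs therefore give the second claim, and they show that the image of $\rho$ contains $\Ss_n$. Finally, $\Pi$ surjects onto $\Gal(\overline\Ff_p/\Ff_p)$, so $\rho$ is surjective.
\end{proof}

The following calculation is the key step. It compares the cyclotomic Frobenius of $B_C$ with the map $\psi$ of Section \ref{sec2}.

\begin{prop}\label{prop:key}
For every $f\in\Ii$, the maps $\varphi f$ and $\psi f$ from $E_n$ to $M_C'$ are homotopic.
\end{prop}
\begin{proof}
We first describe $\psi\colon M_C\to M'_C$. The Tate-valued Frobenius of a spherical monoid algebra is induced by the $p$-th power map \cite[\S IV.3]{NS18}. Each Teichm\"uller element $[a]$ of $\Ww(\Oo_C)$ is the image of the generator under a map from $\Ss[\mathbb N[1/p]]$. By naturality, $\psi([a])=[a^p]$. So $\psi$ induces $a\mapsto a^p$ on the residue field $C$.

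Let $w(z)\in C[[z]]$ be the image of the coordinate $z$ under $\psi$. It is an isomorphism $G_{\varpi^q}\to G_{\varpi^p}$. By naturality for the equivariant map $e\to B_C$, it is the image of the Tate-valued Frobenius of $z\in e^0(BT)$. The latter is the image of the total power of $z$ in
\[e^0(BC_p\times BT)=\pi_0E[[s_0,z]]/[p](s_0),\]
and the total power is congruent to $z^p$ modulo $s_0$. Hence $w$ has coefficients in $\Oo_C$, and $w(z)\equiv z^p$ modulo an element of the maximal ideal.

Thus $w(z)^{p^n}$ is an endomorphism of $G_{\varpi^q}$ over $\Oo_C$. We claim that
\begin{equation}\label{eq:w}
w(z)^{p^n}=[p]_{G_{\varpi^q}}(z).
\end{equation}
Let $\delta$ be the difference of these two endomorphisms, and let $\|\cdot\|$ be the supremum of the absolute values of the coefficients. Both endomorphisms are congruent to $z^q$ modulo an element of the maximal ideal, so $\|\delta\|<1$. Since $[p]$ is finite and free, $\|\delta\circ[p]\|=\|\delta\|$. Since $[p]$ has no terms of degree less than $p$, $\|[p]\circ\delta\|\leq\|\delta\|^p$. But $\delta$ commutes with $[p]$, so $\delta=0$.

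Now let $f=(\iota,y)$. Write $y^{(r)}$ for the series obtained by raising the coefficients of $y$ to the $r$-th power. Then
\[\varphi f=\bigl(\iota^q,\ y^{(q)}(z)\bigr),\qquad \psi f=\bigl(\iota^p,\ y^{(p)}(w(z))\bigr).\]
The embeddings agree, because $a^q=a^p$ on $\Ff_{p^n}$. By \eqref{eq:w},
\[\bigl(y^{(p)}(w(z))\bigr)^{p^n}=y^{(q)}\bigl(w(z)^{p^n}\bigr)=[p]_{\Gamma_n}\bigl(y^{(q)}(z)\bigr)=\bigl(y^{(q)}(z)\bigr)^{p^n}.\]
Hence the two series agree as well.
\end{proof}

\section{The proof of Theorem \ref{thm2}}\label{sec5}
Let $V\subseteq\Gg_n$ be open. By \eqref{eq:DH},
\[L_{K(n)}(M_C\otimes A_V)\simeq\prod_{\Ii/V}M_C,\]
and $\Map(A_V,M_C)=\Ii/V$. The $M_F$-module $M_C$ is the completion of a nonzero free module. By faithful flatness, $L_{K(n)}(M_F\otimes A_V)$ is therefore a Lubin--Tate ring. Its residue ring is the finite \'etale $F$-algebra with geometric fiber $\Ii/V\cong\Gg_n/V$, namely $D_V$. Hence
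\[L_{K(n)}(M_F\otimes A_V)\simeq M_{D_V}.\]
The group $\Gg_h$ acts on this ring through $M_F$, and so it acts on $D_V$ and on $B_{D_V}$. We obtain a $\Gg_h$-invariant map $f_V\colon A_V\to M_{D_V}$, natural in the orbit $\Gg_n/V$.

For any $D$, the space $\Map(A_V,M_D)$ is the set of $F$-algebra maps $D_V\to D$. Two such maps are equal if they agree after composition with every $D\to C$. The same holds for $M'_D$, which is equivalent to $M_D$ via $\varphi$. Every map $A_V\to M_C$ extends to $E_n$. So Proposition \ref{prop:key} gives a unique homotopy $\varphi f_V\simeq\psi f_V$. Since localization preserves equalizers, $f_V$ lifts naturally to $L_{K(n)}\Rr(B_{D_V})$. Define
\[R_V:=\tau_{\geq0}\Bigl(A_V\times_{L_{K(n)}\Rr(B_{D_V})}\Rr(B_{D_V})\Bigr).\]

The spectrum $\Rr(B_{D_V})$ is the fiber of a map between two spectra which admit the structure of $K(h)$-acyclic $e$-modules. Hence it is $T(h)$-acyclic, and its $K(n)$-localization map is a $T(n)$-equivalence. It follows that $R_V$ is $T(h)$-acyclic and that $R_V\to A_V$ is a $T(n)\oplus T(h)$-equivalence. By (b),
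\begin{equation}\label{eq:model}
\Kk(A_V)\simeq\Kk(R_V)\simeq\Tt(\THH(R_V)).
\end{equation}
The projection $R_V\to\Rr(B_{D_V})$ gives a cyclotomic map $\THH(R_V)\to B_{D_V}$. We extend it $B$-linearly to
\[c_V\colon B\otimes\THH(R_V)\longrightarrow B_{D_V}.\]
All these maps are natural in $\Gg_n/V$ and $\Gg_h$-equivariant, where $\Gg_h$ acts trivially on $A_V$.

\begin{prop}\label{prop:comparison}
The map $\Tt(c_V)$ is an equivalence.
\end{prop}
\begin{proof}
Choose $U\subseteq V$ open and normal in $\Gg_n$. Then $D_U$ is a Galois algebra over $F$ with group $\Gg_n/U$. By the second part of Lemma \ref{lem:almost}, it suffices to show that $\Tt$ inverts the first map in
\[B_{D_U}\otimes\THH(R_V)\longrightarrow B_{D_U}\otimes_BB_{D_V}\longrightarrow\prod_{\Gg_n/V}B_{D_U}.\]
We have $D_U\otimes_FD_V\cong\prod_{\Gg_n/V}D_U$. So $\Tt$ inverts the second map, by the first part of Lemma \ref{lem:almost} and \eqref{eq:T}.

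By naturality, the composite is the base change along $\THH(R_U)\to B_{D_U}$ of the map
\[\THH(R_U\otimes R_V)\longrightarrow\THH\Bigl(\prod_{\Gg_n/V}R_U\Bigr)\simeq\prod_{\Gg_n/V}\THH(R_U).\]
The map $R_U\otimes R_V\to\prod R_U$ is a $T(n)$-equivalence by \eqref{eq:DH}, and both sides are $T(h)$-acyclic. Apply Lemma \ref{lem:purity} with $Z=B_{D_U}\otimes\THH(R_U)^{\otimes j}$ for $j\geq0$. It shows that $\Tt$ inverts every term of the bar construction computing this base change. By (a), $\Tt$ inverts the composite, and hence also the first map.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
For open $V$, combine \eqref{eq:model}, Lemma \ref{lem:shift}, Proposition \ref{prop:comparison} and Proposition \ref{prop:BD} to get
\[E\hot\Kk(A_V)\simeq\Tt(B\otimes\THH(R_V))\simeq\Tt(B_{D_V})\simeq E(D_V)^{h\Fr}.\]
For closed $H$, the map $\colim_{V\supseteq H}A_V\to E_n^{hH}$ is a $K(n)$-equivalence of $L_n$-local rings. So $\Kk$ inverts it by (b). Algebraic $K$-theory preserves filtered colimits, and $D_H=\colim D_V$. The theorem follows by taking the $K(h)$-local colimit. Its last sentence is obtained by reducing modulo $\mm$.
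\end{proof}

\section{The proof of Theorem \ref{thm1}}\label{sec6}
Let $V$ be open, and write $\Kk_V=\Kk(A_V)$ and $\Bb=E\hot\Kk_V\simeq E(D_V)^{h\Fr}$. A point $f\in\Ii/V$ is a map $D_V\to C$, so it defines
\[\epsilon_f\colon\Kk_V\longrightarrow\Tt(B_{D_V})\longrightarrow\Tt(B_C)\simeq E.\]
By functoriality, $\epsilon_{\pi f}\simeq\bar\pi\circ\epsilon_f$ for $\pi\in\Pi$. We regard $E$ as a $\Kk_V$-algebra via $\epsilon=\epsilon_{f_0}$. The stabilizer of $f_0$ in $\Ii/V$ is $\Pi_V$, so this group acts on $E$ by $\Kk_V$-algebra maps. We first compute the tensor square of $E$.

\begin{prop}\label{prop:torsor}
The action of $\Pi_V$ induces an equivalence $E\hot_{\Kk_V}E\simeq E(\Cont(\overline\Pi_V,k))$.
\end{prop}
\begin{proof}
Let $D_0\subseteq C$ be the image of $D_V$ under $f_0$. It is a field factor of $D_V$, with absolute Galois group $\Gal(F)\cap\Pi_V$. Let $D_\infty$ be its maximal pro-$p$ extension, and let $N=\Gal(D_\infty/D_0)$. By Artin--Schreier theory, $a\mapsto a^q-a$ is surjective on $D_\infty$. Hence $E(D_\infty)^{h\Fr}\simeq E$.

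If a finite $p$-group $N'$ acts on a $K(h)$-local $\Ee_\infty$-ring $X$, then $X\hot_{X^{hN'}}X\simeq\prod_{N'}X$. This follows from \cite[Theorem 5.4.3]{HL13}, by which homotopy fixed points identify $K(h)$-local spectra with $N'$-action with modules over the cochains on $BN'$. Apply this to $E(D')^{h\Fr}$ for the finite Galois subextensions $D'$ of $D_\infty/D_0$, and pass to the colimit. We obtain
\begin{equation}\label{eq:N}
E\hot_{\Bb}E\simeq E(\Cont(N,k)),
\end{equation}
where both maps $\Bb\to E$ are the $E$-linear extension of $\epsilon$.

Now put $X=E\hot_{\Kk_V}E\simeq E\hot_{\Bb}(E\hot E)$. Recall that $E\hot E\simeq E(\Cont(\Gg_h,k))$. Thus $\pi_*(X/\mm)$ is a sheaf on $\Gg_h$. Its stalk at $g$ is the homotopy of $(E\hot_{\Bb}E)/\mm$, where the second map $\Bb\to E$ now extends $g\circ\epsilon\simeq\epsilon_{\pi f_0}$, for any lift $\pi$ of $g$.

If $g$ is not in the image of $\Pi_V$, then $f_0$ and $\pi f_0$ lie on different factors of $D_V$, and the stalk is zero. Otherwise $g\circ\epsilon\simeq\epsilon$, and the stalk is given by \eqref{eq:N}. So $X/\mm$ is even, and $a^q=a$ holds in $\pi_0(X/\mm)$. Therefore $X\simeq E(\Cont(S,k))$, where $S$ is the profinite set
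\[S=\Map_E(X,E)=\Map_{\Kk_V}(E,E).\]
Composition on $S$ is continuous, since it is induced by the comultiplication of $X$. The stalks show that $S\to\Gg_h$ has the same image as $\Pi_V$, and that its fiber over the identity is $N$. Hence $\Pi_V\to S$ induces an isomorphism of abstract groups $\overline\Pi_V\cong S$. It is a homeomorphism on $N$.

It remains to compare the two topologies on this group. The maximal pro-$p$ Galois group of a field of characteristic $p$ is a free pro-$p$ group. For $D_0$ it has infinite rank, so $N$ has trivial center. Thus the map
\[\overline\Pi_V\longrightarrow\Gg_h\times\prod_{\nu\in N}N,\qquad \pi\longmapsto\bigl(\bar\pi,(\pi\nu\pi^{-1})_\nu\bigr)\]
is injective. It is continuous for both compact topologies, so they agree.
\end{proof}

Recall from \cite[\S3]{Mat16} that a map $\Kk'\to E$ of $K(h)$-local $\Ee_\infty$-rings with fiber $I$ is descendable if and only if the map $I^{\hot d}\to\Kk'$ is null for some $d$. Here the tensor power is taken over $\Kk'$.

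\begin{prop}\label{prop:desc}
The map $\Kk_V\to E$ is descendable, with an exponent $d$ independent of $V$.
\end{prop}
\begin{proof}
By the Hopkins--Ravenel theorem \cite[Proposition 10.10]{Mat16}, the $K(h)$-local sphere is a retract of an iterated extension of $d_0$ modules over $E$, for some $d_0$. So $\Kk_V$ is a retract of an iterated extension of $d_0$ modules over $\Bb$.

A $\Bb$-module $M$ is the fiber of $1-\Fr$ on $E(D_V)\hot_{\Bb}M$. The map $E(D_V)\to\prod_{f\in\Ii/V}E(C)$ has an $E(D_V)$-linear retraction, because $E(C)$ is a completed free module over each factor of $E(D_V)$. Hence $E(D_V)\hot_{\Bb}M$ is a retract of a finite sum of $E$-modules, on which $\Kk_V$ acts through the maps $\epsilon_f$.

By Proposition \ref{prop:rho}, each $\epsilon_f$ differs from $\epsilon$ by an automorphism of $E$. So $\Kk_V$ is built by $2d_0$ steps of extensions and retracts from modules over the $\Kk_V$-algebra $E$. The map $I\to\Kk_V$ becomes null after tensoring with any such module. Thus $d=2d_0$ works.
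\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Write $H$ as the intersection of a decreasing sequence of open subgroups $V$, and put $\Kk_H=\Kk(E_n^{hH})$. This is the $K(h)$-local colimit of the $\Kk_V$, so it maps to $E$. Let $I_V$ and $I_H$ be the fibers of the maps to $E$.

The module $I_H^{\hot d}$ is the sequential colimit of the base changes of the $I_V^{\hot d}$. By Proposition \ref{prop:desc}, the map $I_H^{\hot d}\to\Kk_H$ is null on each of these. So it lies in the $\lim^1$ term of the Milnor sequence. Its tensor square is then null, because $\lim^2$ vanishes on towers; compare \cite[Lemma 11.22]{BS17}. Thus $\Kk_H\to E$ is descendable.

We have $\overline\Pi_H=\lim\overline\Pi_V$. By Proposition \ref{prop:torsor}, the Amitsur complex of $\Kk_H\to E$ is therefore the cosimplicial Lubin--Tate ring $E(\Cont(\overline\Pi_H^{\,\bullet},k))$. Descendability gives $\Kk_H\simeq E^{h\overline\Pi_H}$, together with the horizontal vanishing line.

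The kernel of $\Pi_H\to\overline\Pi_H$ is the absolute Galois group of a field of characteristic $p$ with no Galois extension of degree $p$. It has no higher cohomology with coefficients in $\Ff_p$. So inflation identifies the continuous cohomology of $\overline\Pi_H$ and $\Pi_H$ with coefficients in $\pi_*E$, and $E^{h\overline\Pi_H}\simeq E^{h\Pi_H}$.

Finally, let $W\subseteq\overline\Pi_H$ be open and normal. The rings $E(\Cont(\overline\Pi_H/W\times\overline\Pi_H^{\,\bullet},k))$ form a descent datum on the split Galois extension of $E$ with group $\overline\Pi_H/W$. By \cite[Proposition 3.22]{Mat16}, it descends to a Galois extension of $\Kk_H$. The colimit of these descent data over $W$ is the descent datum of the $\Kk_H$-algebra $E$. Hence $E$ is the $K(h)$-local colimit of these finite Galois extensions.
\end{proof}

\section{The proof of Theorem \ref{thm3}}\label{sec7}
The idea is that a complex orientation forces strict automorphisms of $\Gamma_h$ to act nontrivially on $E$-homology, while Proposition \ref{prop:rho} provides some which act trivially.

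\begin{proof}[Proof of Theorem \ref{thm3}]
Suppose that $\Kk(R)$ is nonzero and complex orientable. By (b), $L_{T(n)}R$ or $L_{T(h)}R$ is nonzero. By Hahn's theorem \cite{Hah16}, $L_{T(n)}R\neq0$ in either case. The chromatic Nullstellensatz \cite{BSY22} then gives a map $R\to E_n(L)$, with $L$ an algebraically closed field of characteristic $p$. So $R$ maps to $L_{K(n)}(E_n\otimes\Ww(L))$. Using (b) and the maps $\THH(R_V)\to B_{D_V}$, we obtain a $\Gg_h$-invariant map
\[\Kk(R)\longrightarrow L_{K(h)}\colim_V\Tt\bigl(B_{D_V}\otimes\THH(\Ww(L))\bigr).\]

The map $\THH(\Ww(L))\to\Ww(L)$ is a $p$-adic equivalence, because $L$ is perfect. As in Proposition \ref{prop:BD}, the ring $L_{K(h)}((B_{D_V}\otimes\THH(\Ww(L)))^{hT})$ is therefore a Lubin--Tate ring. Its residue ring is
\[\Lambda_V=(\Oo_{D_V}\otimes_{\Ff_p}L)^\wedge_s[1/s].\]
The map $\varphi$ acts on $\Lambda_V$ by $\Fr$ on $D_V$ and by the $p$-th power map on $L$. The complex orientation now gives a $\Gg_h$-equivariant $k$-algebra map
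\[E_0(\mathrm{MU})/\mm\longrightarrow\Lambda:=\colim_V\Lambda_V^{\varphi=1},\]
and $\Lambda$ is a nonzero ring.

The ring $D_V$ is a finite product of completed perfections of Laurent series fields over finite fields. Let $k_V\subseteq D_V$ be the product of these finite fields. Then $\Lambda_V$ is a finite product of completed perfections of Laurent series fields over the factors of $k_V\otimes_{\Ff_p} L$. A power of $\varphi$ preserves each factor and its constants, and multiplies the valuation by a number greater than one. So every element fixed by $\varphi$ is constant, that is, $\Lambda_V^{\varphi=1}\subseteq k_V\otimes_{\Ff_p} L$.

Since $h\geq2$, there is a strict automorphism $g\neq1$ of $\Gamma_h$ of reduced norm one. By Proposition \ref{prop:rho}, it has an inertial lift $\pi$ which fixes $\Ii$ pointwise. Thus $f\circ g=\pi\circ f$ for every $F$-algebra map $f\colon D_V\to C$. It follows that $g$ acts trivially on each $k_V$, and hence on $\Lambda$.

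On the other hand, $E_0(\mathrm{MU})/\mm$ classifies coordinates on $\Gamma_h$ with leading term $z$, and $g$ acts on them by substitution. We have therefore found an invertible power series $b(z)\in\Lambda[[z]]$ with $b(g(z))=b(z)$. This forces $g(z)=z$, a contradiction.
\end{proof}

\end{document}
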